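\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\B}{{\mathsf B}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sph}{\mu_{\mathrm{sph}}}
\newcommand{\cone}{\mu_{\mathrm{cone}}}
\newcommand{\convlaw}{\stackrel{\text{\tiny law}}{\longrightarrow}}
\let\phi=\varphi
\allowdisplaybreaks

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}

\title{Two-dimensional random interlacements:\\
scaling limits of the vacant set at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

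\begin{document}
\maketitle

\begin{abstract}
The vacant set of two-dimensional random interlacements at the critical level $\alpha=1$ is known to be infinite. We find its scaling limit. With an explicit random normalization, the counting measure on the vacant sites of a large disk converges to the area measure of the critical quantum sphere. An annulus at a large deterministic scale is fully covered with probability tending to~$\frac12$; otherwise, its vacant sites are asymptotically distributed as a critical Gaussian multiplicative chaos.
\end{abstract}

We study the random interlacements on~$\Z^2$ introduced by Comets, Popov and Vachkovskaia~\cite{CPV16}. Roughly speaking, this is a Poisson cloud of doubly infinite paths of the simple random walk (SRW) conditioned to avoid the origin, with intensity proportional to a level $\alpha>0$. The \emph{vacant set}~$\V^\alpha$ consists of the sites missed by all the paths. It is a.s.\ infinite for $\alpha<1$ and a.s.\ finite for $\alpha>1$~\cite{CPV16}. The critical vacant set $\V:=\V^1$ is a.s.\ infinite too: this was stated in~\cite{CP17}, and the proof was corrected and simplified by Collin and Popov~\cite[Theorem~1]{CP22}. They find one vacant site in a remote disk with probability bounded from below, and then apply a 0-1 law.

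Here we determine how many vacant sites there are and where they lie. The answer involves two critical ($\gamma=2$) Liouville measures, defined below. We view~$\Z^2$ as a subset of~$\C$ and write $\B(R)=\{x\in\Z^2:|x|\le R\}$.

\begin{theo}
\label{t_shape}
The following holds as $R\to\infty$.
\begin{itemize}
\item[(i)] Let $X_R$ be uniformly chosen in $\V\cap\B(R)$. Then $\IP[X_R=0]\to0$, and the uniform probability measure on $\{x/X_R: x\in\V\cap\B(R)\}$ converges in law to the unit-area critical quantum sphere with marked points $0,1,\infty$.
\item[(ii)] Fix $0<c_1<c_2$ and let $\mathbb A=\{c_1\le|z|\le c_2\}$. Then $\IP[R^{-1}\V\cap\mathbb A\ne\emptyset]\to\frac12$. Conditionally on this event, the uniform probability measure on $R^{-1}\V\cap\mathbb A$ converges in law to the normalized restriction to~$\mathbb A$ of the critical chaos~$\cone$.
\end{itemize}
\end{theo}

This follows from Theorem~\ref{t_main} below, which also gives the asymptotics of the number of vacant sites, constant factor included. The proof uses neither cover time estimates nor the 0-1 law.

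The closest earlier result on the shape of an uncovered set is due to Abe and Biskup~\cite{AB22}. They run SRW in a wired planar domain for a fraction $\theta<1$ of the cover time, and show that the unvisited sites converge to a \emph{subcritical} Liouville measure. Critical chaos appears in the recent limit laws for cover times~\cite{LS26,Z26}, which concern the last few unvisited sites. Our regime lies between these two, with $\exp(\Theta(\sqrt{\ln R}))$ vacant sites. For the free field, the corresponding range of heights was studied, in an integrated sense, in~\cite{BGL}.

Several ideas are borrowed. That critical vacant sites are produced by downward fluctuations of excursion counts is the insight of~\cite{CP17,CP22}. As in~\cite{AB22}, we reach the free field through an isomorphism theorem. Our treatment of local times of circles by zero-dimensional Bessel processes, including the removal of the conditioning on exit points, follows Jego~\cite{J20,J21}. The truncated second moment and the view from a typical particle are standard for multiplicative chaos and branching random walks, see e.g.~\cite{AS14,Be17}.

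Let us now define the limiting measures. Let~$g$ be the zero-boundary Gaussian free field (GFF) in the unit disk, with covariance $\ln\frac1{|z-z'|}+O(1)$ in the bulk. Let~$g_\delta$ denote its averages over circles of radius~$\delta$, and put $U_\delta=2\ln\frac1\delta-g_\delta$. We use the following known facts, as $\delta\to0$.
\begin{itemize}
\item[(G1)] The measure $\delta^{-2}U_\delta e^{-2U_\delta}dz$ converges vaguely in probability~\cite[Theorem~1.1]{Po18}. The limit, called critical chaos, is a positive measure with full support and no atoms~\cite{DRSV}.
\item[(G2)] The measure $\sqrt{\ln(1/\delta)}\,\delta^{-2}e^{-2U_\delta}dz$ converges to $\sqrt{2/\pi}$ times that limit~\cite{HRV,JS17}.
\item[(G3)] On each compact set, $\min U_\delta\to\infty$ in probability~\cite[Theorem~1.1]{Ac14}.
\end{itemize}
Let $h^\dagger$ be the whole-plane GFF minus its averages over the circles centered at~$0$. Its covariance is $\ln\frac{|z|\vee|z'|}{|z-z'|}$. On a disk away from~$0$ it is a zero-boundary GFF plus a continuous Gaussian function, so (G1)--(G3) also hold for
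\[
 U^\dagger_\delta(z)=2\ln(|z|/\delta)-h^\dagger_\delta(z).
\]
Let $\lambda=\lim\delta^{-2}U^\dagger_\delta e^{-2U^\dagger_\delta}dz$. This is a measure on $\C^*=\C\setminus\{0\}$ whose law is invariant under dilations. Independently of it, let~$\mathcal B$ be a two-sided standard Brownian motion, and let $(\RR_u)_{u\ge0}$, $(\RR_{-u})_{u\ge0}$ be independent three-dimensional Bessel processes started at~$0$. Set
\[
 \cone(dz)=e^{2\mathcal B_{\ln|z|}}\lambda(dz),\qquad
 \sph(dz)=e^{-2\RR_{\ln|z|}}\lambda(dz).
\]
We will see that $\sph$ is a.s.\ finite. Normalize it to have mass one, sample a point~$X$ from it, and push it forward by $z\mapsto z/X$. The result is what we call the unit-area critical quantum sphere. This is the $\gamma=2$ version of the Bessel description of quantum spheres in~\cite{DMS}; see~\cite{OAI} for a construction by a limit from $\gamma<2$, which we do not use.

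Next, we set up the discrete notation. Let~$a(\cdot)$ be the potential kernel of SRW, and put
\[
 \rho(x)=\tfrac\pi2a(x)=\ln|x|+\kappa+O(|x|^{-2}),\qquad r(s)=e^{s-\kappa},
\]
where $\kappa=\gamma_{\mathrm{Euler}}+\frac32\ln2$. We work on the cable graph~$\G$, the union of the edges of~$\Z^2$, as in~\cite{Lu16}. Each edge has resistance~$2\pi$, and local times of Brownian motion on~$\G$ are normalized so that the Green functions are those of this electrical network. Extended linearly to the edges, $\rho$ is harmonic off the origin and has total flux~$1$. By the reflection principle, it is constant on no edge.

Replacing SRW steps by Brownian motion on~$\G$, the critical interlacement becomes the interlacement at level~$2$ of the $\rho$-transform of this motion, that is, of the network with conductances multiplied by~$\rho^2$. In particular, the number of paths that visit $\{\rho\le s\}$ is Poisson with mean~$2s$. Let~$L_u$ be the total local time of the paths at $u\in\G$. Then $\V=\{x\in\Z^2:L_x=0\}$ a.s.

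For $x\in\Z^2$ and $s\ge0$, let
\[
 D^x_s=\{u\in\G:\rho(u-x)\le s\},\qquad \Gamma^x_s=\{u\in\G:\rho(u-x)=s\}.
\]
The set $\Gamma^x_s$ is finite and lies within distance $O(1)$ of a circle of radius~$r(s)$. Let $\omega^x_s$ be its hitting distribution for Brownian motion started at~$x$. The mass of a point is the flux of $\rho(\cdot-x)$ through it, so
\begin{equation}
\label{frostman}
 \omega^x_s(\text{any disk of radius }l)\le Cle^{-s},\qquad l\ge1 .
\end{equation}
Write $\av f^x_s=\int f\,d\omega^x_s$ and
\[
 S^x_s=\sqrt{2\av L^x_s},\qquad W^x_s=2s-S^x_s .
\]
We omit the superscript when $x=0$. Thus $W_s$ measures the deficit of local time at distance~$r(s)$ from the origin; it will turn out to be close to a standard Brownian motion. Finally, define
\[
 K_s=\frac{2|W_s|}{s}\exp\Big(2W_s-\frac{W_s^2}{2s}-2\kappa\Big).
\]

\begin{theo}
\label{t_main}
Let $R=r(n)$, where the real number~$n$ tends to infinity.
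\begin{itemize}
\item[(i)] Let $\tau$ be the first point where~$W$ attains its maximum~$M$ over $[0,n]$. Then, for the weak topology on finite measures on~$\C$,
\[
 \Big(\frac\tau n,\ \frac M{\sqrt n},\ \frac1{K_\tau}\sum_{x\in\V\cap\B(R)}\delta_{x/r(\tau)}\Big)\convlaw(\vartheta,\mathcal M,\sph).
\]
Here $\vartheta$ and $\mathcal M$ are the location and the value of the maximum of a standard Brownian motion on $[0,1]$, independent of~$\sph$.
\item[(ii)] For the vague topology on~$\C^*$,
\[
 \Big(\frac{W_n}{\sqrt n},\ \frac1{K_n}\sum_{x\in\V}\delta_{x/R}\Big)\convlaw\big(\xi,\ \mathbf 1_{\{\xi>0\}}\cone\big),
\]
where $\xi$ is standard Normal and independent of~$\cone$. Moreover, for every compact $\mathbb A\subset\C^*$ we have $\IP[W_n<0,\ R^{-1}\V\cap\mathbb A\neq\emptyset]\to0$.
\end{itemize}
\end{theo}

Theorem~\ref{t_shape} follows by the continuous mapping theorem. Indeed, $\lambda$ has full support and, by dilation invariance, a.s.\ gives no mass to a fixed circle centered at~$0$.

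The plan of the proof is as follows. Given $W^x_s=v$, the site~$x$ is vacant with probability about $e^{-2s+2v-v^2/2s}$. This expectation is dominated by rare large clusters, so we count only the \emph{good} vacant sites, those for which $W^x$ stays below a barrier. The barrier produces the prefactor $2W_s/s$ in~$K_s$ and the factor~$U_\delta$ in~(G1). The good sites obey a law of large numbers, and the isomorphism theorem identifies their density. It then remains to show that almost all vacant sites are good.

Throughout, we put
\[
 k=\lceil\ln^3n\rceil,\qquad \ell=k^9,
\]
and fix a small $\eps>0$, on which the constants $c,C$ may depend. We write ``w.h.p.'' for ``with probability tending to~$1$''. Random $o(1)$ terms tend to zero in probability, uniformly over the indicated range of parameters.

We begin with the link to the free field. Let~$\phi$ be the GFF on~$\G$ pinned to zero at the origin, independent of~$L$. On~$\Z^2$ its covariance is $G(x,y)=\rho(x)+\rho(y)-\rho(x-y)$, and it is interpolated by independent Brownian bridges along the edges. Hence, for $u,v\in\G$,
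\begin{align}
 G(u,v)&=\rho(u)+\rho(v)-\kappa-\ln(1+|u-v|)+O\big((1+|u-v|)^{-1}\big),\label{green}\\
 \av{G(u,\cdot)}^x_s&=\rho(u)+\big(s\vee\rho(x)\big)-\big(s\vee\rho(u-x)\big).\label{newton}
\end{align}
For~\eqref{newton}, note that both sides are bounded in~$u$, vanish at~$0$, and have the same Laplacian elsewhere.

Sznitman's isomorphism theorem~\cite{Sz12}, extended to cable graphs in~\cite{Lu16}, states the following. If $\hat L$ is the local time of the interlacement at level~$u$ on a transient network and~$\hat\phi$ is an independent GFF there, then $2\hat L+\hat\phi^2$ has the law of $(\sqrt{2u}-\hat\phi)^2$. In our case $u=2$, $\hat L=L/\rho^2$ and $\hat\phi=\phi/\rho$. So, on an extended probability space, there is a copy~$\psi$ of~$\phi$ such that
\begin{equation}
\label{iso}
 2L+\phi^2=\Psi^2,\qquad \Psi:=2\rho-\psi .
\end{equation}
On~$\Z^2$ this is the pinned isomorphism of Rodriguez~\cite{Rod19}. Note that $\psi$ is not independent of~$\phi$. By~\eqref{newton}, each of
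\[
 B_s=\av\psi_s,\qquad\beta_s=\av\phi_s
\]
is a standard Brownian motion, and the field $\psi^\dagger_u=\psi_u-B_{\rho(u)}$ is independent of~$B$.

Let $Q^x_s(f)=\av{f^2}^x_s-(\av f^x_s)^2$. Averaging~\eqref{iso} gives
\begin{equation}
\label{iso_av}
 (S^x_s)^2=(\av\Psi^x_s)^2-(\av\phi^x_s)^2+Q^x_s(\Psi)-Q^x_s(\phi).
\end{equation}
The law of $Q^x_s(\phi)$ does not depend on~$x$. On~$\Gamma_s$, the field $\phi-\av\phi_s$ has covariance $s-\ln(1+|u-v|)+O(1)$. So $Q_s(\phi)$ has mean $q_s=s+O(1)$ and, by~\eqref{frostman}, bounded variance. Since it is a Gaussian quadratic form,
\begin{equation}
\label{Qtail}
 \IP\big[|Q^x_s(\phi)-q_s|>y\big]\le Ce^{-cy},\qquad s\ge1,\ y>0 .
\end{equation}

We also need a purely Gaussian fact, whose proof is postponed to the end of the note. For an integer~$j$, set
\begin{gather*}
 t=j-\ell,\qquad A_j=\{x\in\Z^2:|\rho(x)-j|\le k\},\\
 Y_x=2(\rho(x)-t)-\av{\psi^\dagger}^x_t\quad(x\in A_j).
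\end{gather*}

\begin{prop}
\label{p_chaos}
Let $\sigma=\sigma(n)\in[\eps n,n]$ be deterministic, let $j=\lfloor\sigma\rfloor$, and define
\[
 \Lambda_\sigma=\frac1{r(t)^2}\sum_{x\in A_j}Y_x^+e^{-2Y_x}\delta_{x/r(\sigma)},\qquad
 \Lambda'_\sigma=\frac{\sqrt\ell}{r(t)^2}\sum_{x\in A_j}e^{-2Y_x}\delta_{x/r(\sigma)} .
\]
Then $\Lambda_\sigma\convlaw\lambda$ vaguely on~$\C^*$. Moreover, for large~$n$, all $i\in\Z$ and all $y>0$,
\begin{equation}
\label{chaos_tail}
 \IP\big[(\Lambda_\sigma+\Lambda'_\sigma)(\{e^i\le|z|\le e^{i+1}\})>y\big]\le Cy^{-c}.
\end{equation}
\end{prop}

Before proving Theorem~\ref{t_main}, we establish four lemmas. The first describes the process~$W$. Let~$\tau'$ be the point where~$B$ attains its maximum over $[0,n]$.

\begin{lem}
\label{l_radial}
\begin{itemize}
\item[(a)] A.s., $W_s=o(s)$. Uniformly in $s\in[n/k,2n]$,
\begin{equation}
\label{WB}
 W_s=B_s+\frac{\beta_s^2}{4s}+o(1).
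\end{equation}
W.h.p., for all $s,s'$ in this range, $|W_s-B_s|\le\ln n$, and $|W_s-W_{s'}|\le k/2$ if $|s-s'|\le3k$.
\item[(b)] We have $\tau-\tau'=o(1)$ and, locally uniformly in~$u$,
\begin{align*}
 \big(\tau/n,\,M/\sqrt n,\,(M-W_{\tau+u})_u\big)&\convlaw(\vartheta,\mathcal M,\RR),\\
 \big(W_n/\sqrt n,\,(W_{n+u}-W_n)_u\big)&\convlaw(\xi,\mathcal B),
\end{align*}
with $\RR$ independent of $(\vartheta,\mathcal M)$ and $\mathcal B$ independent of~$\xi$. The left-hand sides differ by $o(1)$ from the same functionals of~$B$.
\item[(c)] The probability that $W_s\le M-|s-\tau|^{2/5}$ for all $s\in[0,n+2]$ with $|s-\tau|\ge p$ tends to~$1$ as $n\to\infty$ and then $p\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
Apply $1/\rho$ to the paths. The number of images that reach height $1/s$ is Poisson$(2s)$, and from then on they are independent time-changed Brownian motions absorbed at~$0$. So the images are the positive excursions of a linear Brownian motion up to local time~$4$. Their total semimartingale local time at height~$1/s$ is $S_s^2/s^2$. By the second Ray--Knight theorem~\cite[Chapter~XI]{RY}, $S_s=sH_{1/s}$, where~$H$ is a zero-dimensional Bessel process started at~$2$. The drift of~$H$ is $-1/(2H)$, so time inversion gives a standard Brownian motion~$B^*$ with
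\begin{equation}
\label{exactW}
 W_s-B^*_s\to\tfrac14\quad\text{a.s. as }s\to\infty.
\end{equation}
W.h.p.\ $|B_s|+|\beta_s|\le\sqrt{s\ln n}$ on $[n/k,2n]$. By~\eqref{iso_av} and~\eqref{Qtail}, w.h.p.
\[
 S_s^2=(2s-B_s)^2-\beta_s^2+O(n^{0.1})
\]
for all $s\in n^{-1}\Z$ in this interval. Taking square roots gives~\eqref{WB} at these points. It extends to all~$s$ by~\eqref{exactW} and the Brownian modulus of continuity. The rest of~(a) follows.

For~$B$ in place of~$W$, statements (b) and~(c) are classical, even with $2|s-\tau'|^{2/5}$ in~(c). Indeed, on the two sides of its maximum the path consists of independent rescaled meanders~\cite{De84}. The meander has a density with respect to the three-dimensional Bessel process that depends only on the endpoint~\cite{Im84}, and $\RR_u/u^{2/5}\to\infty$ a.s.

These statements pass to~$W$ as follows. On $[0,n/k]$ we have $\max|W|=o(\sqrt n)$ by~\eqref{exactW}. For $s\ge n/k$ with $|s-\tau'|\ge k$, we use $|W_s-B_s|\le\ln n=o(k^{2/5})$. On intervals of length $2k$ in $[n/k,2n]$, the correction $\beta_s^2/4s$ in~\eqref{WB} varies by~$o(1)$. As $\RR$ vanishes only at~$0$, we get $\tau-\tau'=o(1)$, and then (b) and~(c).
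\end{proof}

\begin{lem}
\label{l_first}
For $x\in\Z^2$ with $0<\rho(x)\le s$,
\[
 \IE\big[e^{-2W_s};\ x\in\V,\ |W_s|\le s\big]\le Ce^{2s-4\rho(x)} .
\]
Consequently, a.s.\ for all large integers~$i$,
\begin{equation}
\label{crude}
 \#\big(\V\cap(D_i\setminus D_{i-1})\big)\le i^2e^{2W_i}.
\end{equation}
\end{lem}

\begin{proof}
Write $\rho=\rho(x)$ and $P=\av\Psi_s$. We intersect with the independent event $\{|\phi_x|\le1\}$, whose probability is at least $c\rho^{-1/2}$. On the intersection, $|\Psi_x|\le1$ by~\eqref{iso}.

By~\eqref{Qtail}, we can choose $C_1$ so that $\IP[Q_s(\Psi)>C_1s]\le Ce^{-5s}$. If $Q_s(\Psi)\le C_1s$ and $S_s\ge s$, then~\eqref{iso_av} gives $S_s\le|P|+C_1$. So the expectation in question is at most
\[
 C\rho^{1/2}\Big(e^{-3s}+e^{-4s}\,\IE\big[e^{2|P|};\ |\Psi_x|\le1\big]\Big).
\]
The variable $\Psi_x$ has mean and variance~$2\rho$, so $\IP[|\Psi_x|\le1]\le C\rho^{-1/2}e^{-\rho}$. Given $\Psi_x=y\in[-1,1]$, the variable~$P$ is Gaussian with mean $2s-\rho+y/2$ and variance $s-\rho/2$. The conditional mean of $e^{2|P|}$ is therefore at most $Ce^{6s-3\rho}$. This proves the first claim. The second follows by summing over~$x$ and applying Markov's inequality and the Borel--Cantelli lemma.
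\end{proof}

Let $\bP_{s,v}$ be the law of $(W_u)_{0\le u\le s}$, where $W_u=2u-S_u$ and $u\mapsto S_{s-u}$ is a zero-dimensional Bessel process started at $2s-v$. Its absorption probability is
\begin{equation}
\label{Pi}
 \Pi_s(v):=\bP_{s,v}[S_0=0]=\exp\Big(-\frac{(2s-v)^2}{2s}\Big)=\exp\Big(-2s+2v-\frac{v^2}{2s}\Big).
\end{equation}
Suppose that $\rho(x)\le2n$ and $1\le s\le\rho(x)-k-1$. Consider the successive excursions of the paths from~$\Gamma^x_s$ to~$\Gamma^x_{s+k}$, and let $N^x_s$ be their number. Let $\OO^x_s$ be the sigma-algebra generated by the paths with these excursions erased, their endpoints being kept.

\begin{lem}
\label{l_decouple}
For large~$n$ we have $\IP[N^x_s>n^6]\le e^{-n^2}$. On $\{N^x_s\le n^6\}$, the law of $(W^x_u)_{u\le s}$ given $\OO^x_s$ and $W^x_s=v$ has density $1+O(e^{-k/2})$ with respect to~$\bP_{s,v}$.
\end{lem}

\begin{proof}
A path started at~$u$ hits~$x$ with probability
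\begin{equation}
\label{hitx}
 \frac{G(u,x)}{2\rho(u)}=\frac12+\frac{\rho(x)-\rho(u-x)}{2\rho(u)} .
\end{equation}
Since $|\rho(u)-\rho(x)|\le1$ on $D^x_{s+k}$, each value of~\eqref{hitx} on $\Gamma^x_{s+k}$ is smaller by at least~$1/n$ than each value on~$\Gamma^x_s$. So after every excursion the path returns to~$\Gamma^x_s$ with probability at most $1-1/n$. The number of paths involved is dominated by a Poisson$(4n+2)$ variable. Outside an event of probability $e^{-n^2}$, there are thus at most $n^2$ paths, each with at most $n^4$ excursions.

Given $\OO^x_s$, the excursions are independent Brownian motions on~$\G$ conditioned on their exit points, because the $\rho$-transform cancels under this conditioning. Suppose first that the exit points are not prescribed. Whatever the starting points, the images of the excursions under $\rho(\cdot-x)$ are then independent time-changed reflected Brownian motions, run from~$s$ until they hit $s+k$. Their total semimartingale local time at height $u\le s$ is $(S^x_u)^2$. By the first Ray--Knight theorem and the additivity of squared Bessel processes, the law of $(W^x_u)_{u\le s}$ given $W^x_s=v$ is exactly~$\bP_{s,v}$.

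It remains to bound the effect of the exit points. Let $\omega=\omega^x_{s+k}$. By the Harnack inequality and the gradient estimate for harmonic functions~\cite[Section~6.3]{LL10}, the hitting law of $\Gamma^x_{s+k}$ from any point of $D^x_{s+1}$ is $(1+O(e^{-k}))\omega$. From~$\Gamma^x_{s+1}$, the motion reaches $\Gamma^x_{s+k}$ before~$\Gamma^x_s$ with probability~$1/k$. Subtracting the paths that return to~$\Gamma^x_s$, we see that the hitting law conditioned on this event is $(1+O(ke^{-k}))\omega$.

Now cut an excursion at its first visit to $\Gamma^x_{s+1}$ after its last visit to~$\Gamma^x_s$. The first piece determines the local times in~$D^x_s$, and given that piece the exit point has law $(1+O(ke^{-k}))\omega$. By Bayes' formula, prescribing the exit points multiplies the joint law of all the first pieces by $1+O(n^6ke^{-k})=1+O(e^{-k/2})$.
\end{proof}

We will apply Lemma~\ref{l_decouple} to at most $e^{Cn}$ pairs $(x,s)$, and to random variables bounded by~$e^{Cn}$. The events $\{N^x_s>n^6\}$ thus contribute at most $e^{Cn-n^2}$, and we omit this term from now on.

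Let $\bB_{s,v}$ be the law of the Brownian bridge $(W_u)_{0\le u\le s}$ from~$0$ to~$v$.

\begin{lem}
\label{l_bridge}
Uniformly in $s\in[\eps n/2,n]$, $|v|\le n^{0.6}$, $b\in[\eps\sqrt n/2,s]$ and events~$E$ determined by $(W_u)_{b\le u\le s}$,
\[
 \bP_{s,v}[E\mid S_0=0]=(1+o(1))\bB_{s,v}[E]+O(n^{-10}).
\]
\end{lem}

\begin{proof}
Run time downwards from~$s$. Stop at the first~$\zeta$ with $|W_\zeta|\ge\zeta^{0.9}$, or at $\zeta=b$ if this comes first. Let $y=2s-v$ and $J=\exp(y^2/2s-S_\zeta^2/2\zeta)$. We compare both laws with the one under which~$S$ is a Brownian motion started at~$y$. By Girsanov's theorem and~\eqref{Pi}, the stopped laws $\bP_{s,v}[\,\cdot\mid S_0=0]$ and $\bB_{s,v}$ have respective densities
\[
 \Big(\frac y{S_\zeta}\Big)^{1/2}\exp\Big(-\frac38\int_\zeta^s\frac{du}{S_u^2}\Big)J
 \qquad\text{and}\qquad\Big(\frac s\zeta\Big)^{1/2}J .
\]
Their ratio is $1+o(1)$, because $S_u=(2+o(1))u$ on $[\zeta,s]$. Finally, $\bB_{s,v}[\zeta>b]=O(n^{-10})$, and so the same bound holds for the other law.
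\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_main}]
Call a pair of integers $(j,w)$ \emph{admissible} if $\eps n\le j\le n$ and $\eps\sqrt n\le w\le\sqrt n/\eps$. For such a pair, recall that $t=j-\ell$ and put $b=w-k^2$. For $x\in A_j$, define
\[
 I_x=\mathbf 1\Big\{x\in\V,\ \max_{[b,t]}W^x\le b\Big\},\qquad
 m_x=\bP_{t,W^x_t}\Big[S_0=0,\ \max_{[b,t]}W\le b\Big].
\]
The site~$x$ is \emph{good} if $I_x=1$. By~\eqref{Pi},
\begin{equation}
\label{mbound}
 m_x\le e^{2b-2t}.
\end{equation}
We treat the two parts of the theorem together, with the following random choices:
\begin{align*}
 &\text{in case (i),}&&\sigma=\tau,\quad\sigma'=\tau',&&j=\lfloor\sigma'\rfloor,\quad w=\lfloor M\rfloor;\\
 &\text{in case (ii),}&&\sigma=\sigma'=n,&&j=\lfloor\sigma'\rfloor,\quad w=\lfloor W_{n+p+1}\rfloor .
\end{align*}
In case~(ii), $p>0$ is arbitrary but fixed, constants may depend on it, and it is enough to consider the sites of $A=\{x:|\rho(x)-n|\le p\}$.

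\smallskip\noindent\textit{Step 1. Scales that can be discarded.}
In case~(i), we sum~\eqref{crude} over $i\le n+2$ and use Lemma~\ref{l_radial}(c). Since $k^{2/5}\gg\ln n$, w.h.p.
\begin{equation}
\label{outside}
 \#(\V\cap\B(R))\le e^{2M+k},\qquad \#\big((\V\cap\B(R))\setminus A_j\big)\le n^{-1}e^{2M}.
\end{equation}
In case~(ii), \eqref{crude} shows that w.h.p.\ $\V\cap A=\emptyset$ on the event $\{W_n\le-\eps\sqrt n\}$. As $\eps$ is arbitrary, this proves the last assertion of the theorem.

By Lemma~\ref{l_radial}(b), in the remaining situations $(j,w)$ is admissible, except on an event whose limiting probability vanishes as $\eps\to0$. So we may work on the event that $(j,w)$ is admissible. There, $\ln(K_\sigma\sqrt n\,e^{-2w})$ is tight, and any set of $o(n^{-1/2}e^{2w})$ sites can be neglected.

\smallskip\noindent\textit{Step 2. A law of large numbers for the good sites.}
For the moment, fix a deterministic admissible pair $(j,w)$, and let $F=\{|W_{j+2k}-w|\le k\}$. Lemma~\ref{l_first} gives
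\begin{equation}
\label{firstF}
 \sum_{x\in A_j}\IP[x\in\V,\,F]\le Ce^{2w+8k}.
\end{equation}
Let $m'_x=\IE[I_x\mid\OO^x_t,W^x_t]$ and $\Delta_x=I_x-m'_x$. By Lemma~\ref{l_decouple}, $m'_x=(1+O(e^{-k/2}))m_x$. Note that $\Delta_x$ is a function of the excursions from $\Gamma^x_t$ to~$\Gamma^x_{t+k}$.

Take $x,y\in A_j$ and put $s=\rho(y-x)-k-1$. If $s>t$, the sets $D^x_{t+k}$ and $D^y_{t+k}$ are disjoint. Then $\Delta_y$ and~$F$ are $\OO^x_t$-measurable, and $\IE[\Delta_x\Delta_y;F]=0$.

If $s\le t$, we use $\Delta_x\Delta_y\le I_xI_y+m'_xm'_y$. Each of these two terms has expectation on~$F$ at most $2e^{2b-2s}\IP[x\in\V,F]$. For $m'_xm'_y$ this follows from~\eqref{mbound}. For $I_xI_y$ it is trivial when $s<b$. When $b\le s\le t$, the event $\{x\in\V\}\cap F$ belongs to~$\OO^y_s$, and Lemma~\ref{l_decouple} gives
\[
 \IE[I_y\mid\OO^y_s]\le\IP[y\in\V,\ W^y_s\le b\mid\OO^y_s]\le2e^{2b-2s}.
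\]

For fixed~$x$, the sum of $e^{-2s}$ over $y\in A_j$ is at most $Cne^{2k}$. Together with~\eqref{firstF}, this shows that for every deterministic $A'\subset A_j$,
\[
 \IE\Big[\Big(\sum_{x\in A'}\Delta_x\Big)^2;F\Big]\le e^{4w-2k^2+11k}.
\]
By Chebyshev's inequality, on~$F$ and outside an event of probability $e^{-k^2+11k}$,
\begin{equation}
\label{LLN}
 \sum_{x\in A'}I_x=\big(1+O(e^{-k/2})\big)\sum_{x\in A'}m_x+O\big(e^{2w-k^2/2}\big).
\end{equation}
Cut $A_j$ into $O(n^2e^{2k})$ pieces~$A'$ by a square grid of mesh $r(j)/n$. We take a union bound over these pieces and over all admissible pairs. For our random pair $(j,w)$, the event~$F$ holds w.h.p.\ by Lemma~\ref{l_radial}(a). So w.h.p.\ \eqref{LLN} holds for this pair and all its pieces. The sum of the additive errors is negligible, and the rescaled pieces have diameter $O(1/n)$.

\smallskip\noindent\textit{Step 3. Evaluation of~$m_x$.}
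Call $x\in A_j$ \emph{regular} if each of
\[
 |Q^x_t(\Psi)-Q^x_t(\phi)|,\qquad|\av\phi^x_t-\beta_{\rho(x)}|,\qquad|Y_x|
\]
is at most $n^{0.1}$. The first quantity is controlled by~\eqref{Qtail}, as~$\rho$ varies by $O(e^{k-\ell})$ on~$\Gamma^x_t$. The other two are absolute values of Gaussians with mean and variance~$O(\ell)$. So, for deterministic~$j$, a site is irregular with probability at most $Ce^{-cn^{0.1}}$.

The quantity $e^{-2t}\#A_j$ and the second moment of $(\sqrt\ell+Y_x^+)e^{-2Y_x}$ are both $e^{O(\ell)}$. We apply~\eqref{mbound}, the Cauchy--Schwarz and Markov inequalities, and a union bound over~$j$. It follows that w.h.p.\ the irregular sites contribute at most $\exp(-n^{0.09})$ to $e^{-2w}\sum m_x$ and to the masses of $\Lambda_{\sigma'}$ and~$\Lambda'_{\sigma'}$. They can be neglected.

Let $x$ be regular and put $v=W^x_t$. By harmonicity, $\av\rho^x_t=\rho(x)$. By the modulus of continuity of~$B$, $\av\psi^x_t=\av{\psi^\dagger}^x_t+B_{\rho(x)}+o(1)$. Taking square roots in~\eqref{iso_av} and then using~\eqref{WB}, we obtain
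\[
 v=2t-2\rho(x)+\av\psi^x_t+\frac{\beta_{\rho(x)}^2}{4\rho(x)}+o(1)=W_{\rho(x)}-Y_x+o(1).
\]
In particular, $v=W_\sigma+O(n^{0.1})$ and $b-v=Y_x+O(k^2)$.

The reflection principle gives $\bB_{t,v}[\max_{[0,t]}W\le b]=1-e^{-2b(b-v)^+/t}$. Also, $\bB_{t,v}[\max_{[0,b]}W>b]=O(n^{-10})$. So Lemma~\ref{l_bridge} yields
\[
 m_x=\Pi_t(v)\Big((1+o(1))\frac{2b(b-v)^+}t+O(n^{-10})\Big).
\]
Here $b/t\sim W_\sigma/\sigma$, $v^2/2t=W_\sigma^2/2\sigma+o(1)$ and $e^{-2t}=e^{-2\kappa}r(t)^{-2}$. Therefore, uniformly over regular sites,
\begin{equation}
\label{m_asymp}
 \frac{m_x}{K_\sigma}=(1+o(1))\,e^{2(W_{\rho(x)}-W_\sigma)}\,\frac{Y_x^++O(k^2)}{r(t)^2}\,e^{-2Y_x}.
\end{equation}

\smallskip\noindent\textit{Step 4. The limit of the good sites.}
By~\eqref{m_asymp}, up to a negligible mass, the measure $K_\sigma^{-1}\sum_{x\in A_j}m_x\delta_{x/r(\sigma')}$ equals
\[
 (1+o(1))\Lambda_{\sigma'}+O(k^2\ell^{-1/2})\Lambda'_{\sigma'}
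\]
weighted by the radial factor $e^{2(W_{\rho(x)}-W_\sigma)}$. Note that $k^2\ell^{-1/2}\to0$.

Since $\sigma'$ is a function of~$B$, and $\psi^\dagger$ is independent of~$B$, Proposition~\ref{p_chaos} applies conditionally on~$B$. Hence $\Lambda_{\sigma'}$ converges to~$\lambda$ jointly with the quantities in Lemma~\ref{l_radial}(b), and~$\lambda$ is independent of their limits. The radial factor converges locally uniformly, to $e^{-2\RR_{\ln|z|}}$ in case~(i) and to $e^{2\mathcal B_{\ln|z|}}$ in case~(ii).

In case~(i) we must also control the mass near $0$ and~$\infty$. By~\eqref{chaos_tail}, outside an event of probability $C\sum_{|i|\ge i_0}\exp(-c|i|^{2/5})$, the $i$th annulus has $(\Lambda_{\sigma'}+\Lambda'_{\sigma'})$-mass at most $\exp(|i|^{2/5})$ for all $|i|\ge i_0$. By Lemma~\ref{l_radial}(c), with probability close to one for large~$i_0$, the radial factor on each of these annuli is at most $C\exp(-2|i|^{2/5})$. So their total contribution tends to zero in probability as $n\to\infty$ and then $i_0\to\infty$. The same argument shows that $\sph$ is finite.

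In view of~\eqref{LLN} and $\sigma-\sigma'=o(1)$, both convergences in the theorem hold if only the good sites are counted.

\smallskip\noindent\textit{Step 5. The other vacant sites in case~(i).}
The idea is that a typical vacant site sees the same picture as the origin. We use the symmetry of~\cite[Theorem~2.3]{CPV16}, in a version for local times. Conditioning on $x\in\V$ removes the paths that hit~$x$. The remaining ones form the interlacement at the same level, with~$\rho$ multiplied by the probability of avoiding~$x$; this is immediate from the formula for the equilibrium measure. By~\eqref{hitx}, the new harmonic function is
\[
 f_x(u)=\tfrac12\big(\rho(u)+\rho(u-x)-\rho(x)\big).
\]
We have $f_x(x+\cdot)=f_{-x}$ and $\IP[x\in\V]=\IP[-x\in\V]$. Writing $\theta_xL=L_{x+\cdot}$, we obtain, for every measurable $\Phi\ge0$,
\begin{equation}
\label{transport}
 \IE\sum_{x\in\V}\Phi(\theta_xL,-x)=\IE\sum_{x\in\V}\Phi(L,x).
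\end{equation}

Let $Z=\#(\V\cap\B(R))$ and $Z_-=\#(\V\cap\B(R/2))$. Like $M$ and~$\tau$, these are functions of~$L$; a superscript~$x$ means that they are evaluated at~$\theta_xL$. Call the pair $(L,x)$ \emph{typical} if
\begin{gather*}
 e^{2M-k}\le Z_-\le Z\le e^{2M+k},\qquad|\rho(x)-\tau|\le2k,\\
 \max_{[0,\tau-\ell/2]}W\le M-2k^2 .
\end{gather*}
W.h.p.\ $A_j\subset\B(R/2)$. Since~$\eps$ is arbitrary, Step~4 then shows that $Z_-\ge n^{-2/3}e^{2M}$ w.h.p. Together with~\eqref{outside} and Lemma~\ref{l_radial}(c), this shows that the proportion of $x\in\V\cap\B(R/2)$ for which $(L,x)$ is not typical tends to zero in probability, hence in mean.

Apply~\eqref{transport} to
\[
 \Phi(L,x)=Z_-^{-1}\,\mathbf 1\{|x|\le R/2,\ (L,x)\text{ is not typical}\}.
\]
Since $Z^x_-\le Z$ for $|x|\le R/2$, we get
\[
 \IE\Big[Z^{-1}\#\{x\in\V\cap\B(R/2):(\theta_xL,-x)\text{ is not typical}\}\Big]\to0 .
\]
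So all but $o(Z)$ of the sites $x\in\V\cap\B(R)$ lie in~$A_j$ and have both $(L,x)$ and $(\theta_xL,-x)$ typical.

Take such a site. Then $e^{2M^x-k}\le Z^x_-\le Z\le e^{2M+k}$, so $M^x\le M+k$. Also $|\tau^x-\tau|\le4k$, so $t\le\tau^x-\ell/2$. Consequently,
\[
 \max_{[0,t]}W^x\le M^x-2k^2\le M+k-2k^2\le b,
\]
and $x$ is good. This proves part~(i).

\smallskip\noindent\textit{Step 6. The other vacant sites in case~(ii).}
Put $s_1=n+p+1$ and $t_1=n-p-k-2$. We first claim that w.h.p.
\begin{equation}
\label{upperbarrier}
 W^x_s\le w+k^2\qquad\text{for all }x\in A,\ s\in[n/k,t_1].
\end{equation}
If this fails, choose a violating pair $(x,s)$ as a measurable function of~$L$. Since $\phi$ is independent of~$L$, Markov's inequality gives $\av{\phi^2}^x_s\le n\ln n$ with conditional probability $1-o(1)$. In that case~\eqref{iso} implies
\[
 2\rho(x)-\av\psi^x_s\le\sqrt{(2s-w-k^2)^2+n\ln n}\le2s-w-k^2+k\ln n .
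\]
W.h.p.\ $w\ge B_{s_1}-\ln n-1$. So it suffices to show that w.h.p.\ no pair $(x,s)$ satisfies
\begin{equation}
\label{highpoint}
 \av\psi^x_s-B_{s_1}\ge2(s_1-s)+k^2/2 .
\end{equation}
By~\eqref{newton}, the left-hand side is centered with variance $s_1-s$. Also by~\eqref{newton}, for $s,s'\in[i-1,i]$,
\begin{align*}
 \IE\big(\av\psi^x_s-\av\psi^{x'}_{s'}\big)^2&\le2\sup_u\big|(s\vee\rho(u-x))-(s'\vee\rho(u-x'))\big|\\
 &\le C\big(|s-s'|+e^{-i}|x-x'|\big).
\end{align*}
For each integer~$i$, split~$A$ into $O(e^{2(s_1-i)})$ blocks of diameter~$e^i$. By Dudley's bound, the supremum of the left-hand side of~\eqref{highpoint} over one block and $s\in[i-1,i]$ has bounded mean. By the Borell--TIS inequality, \eqref{highpoint} occurs there with probability at most $Ce^{-2(s_1-i)-k^2}$. Summing over the blocks and over~$i$ proves~\eqref{upperbarrier}.

On the event~\eqref{upperbarrier}, if $x\in\V\cap A$ is not good, then $W^x$ belongs to
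\[
 E=\Big\{\max_{[b,t]}W>b,\ \max_{[n/k,t_1]}W\le b+2k^2\Big\}.
\]
We check that, for $b\le v\le b+2k^2$,
\begin{equation}
\label{bridgeE}
 \bB_{t_1,v}[E]\le C\,\frac{k^2}{\sqrt\ell}\cdot\frac{k^2}{\sqrt n}=\frac C{\sqrt{kn}} .
\end{equation}
Outside an event of probability $O(n^{-10})$, the bridge stays below~$b$ on $[0,n/k]$ and satisfies $|W_t|\le2\sqrt n/\eps$. Then~$E$ requires two things.

First, the bridge must stay below $v+2k^2$ on $[t,t_1]$, an interval of length at least~$\ell/2$. Read backwards on this interval, it has density at most $(t_1/t)^{1/2}e^{v^2/2t_1}\le C$ with respect to Brownian motion started at~$v$. So this has probability at most $Ck^2/\sqrt\ell$.

Second, its maximum over $[0,t]$ must lie in $(b,b+2k^2]$. Given the path on $[t,t_1]$, this maximum has distribution function $y\mapsto1-e^{-2y(y-W_t)/t}$ for $y\ge W_t^+$. The derivative is at most $C/\sqrt n$ on the interval in question. This proves~\eqref{bridgeE}.

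Now condition on $\OO^x_{t_1}$, which determines~$w$, and on $v=W^x_{t_1}$. If $v>b+2k^2$, then $W^x\notin E$. If $v<b$, then~$x$ is vacant with conditional probability at most $2e^{2b-2t_1}$. In the remaining case, by Lemmas~\ref{l_decouple} and~\ref{l_bridge} and by~\eqref{bridgeE}, the conditional probability of $\{x\in\V,W^x\in E\}$ is at most $C/\sqrt{kn}$ times that of $\{x\in\V\}$. Using Lemma~\ref{l_first} with $s=s_1$, we obtain
\[
 \IE\Big[e^{-2w}\,\#\{x\in\V\cap A:W^x\in E\};\ (j,w)\text{ admissible}\Big]\le Ce^{2k-2k^2}+\frac C{\sqrt{kn}} .
\]
So the number of vacant sites of~$A$ that are not good is $o(n^{-1/2}e^{2w})$. This proves part~(ii), and Theorem~\ref{t_main} is established modulo Proposition~\ref{p_chaos}.
\end{proof}

It remains to prove the Gaussian statement.

\begin{proof}[Proof of Proposition~\ref{p_chaos}]
We first obtain the tail bound in the continuum, and then compare the two fields.

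\smallskip\noindent\textit{Step 1.}
For the GFF~$g$ in the unit disk and $\delta\le\frac14$, let
\[
 T_\delta=\int_{|z|<1/2}\big(\sqrt{\ln(1/\delta)}+U_\delta^+\big)\delta^{-2}e^{-2U_\delta}\,dz .
\]
By (G1)--(G3), there is~$y_0$ such that $\IP[T_\delta>y_0]\le\frac14$ for all such~$\delta$. Self-similarity turns this into a polynomial tail bound, as follows.

For small~$\eta$, place at least $c\eta^{-2}$, and at most $\eta^{-2}$, disjoint disks of radius~$\eta$ in $\{|z|<\frac12\}$. In the $i$th disk, $g=g^i+f^i$, where the~$g^i$ are independent rescaled copies of~$g$ and $f^i$ is harmonic. On the concentric disk of radius~$\eta/2$, the field~$f^i$ has variance at most $\ln\frac1\eta+C$ and bounded expected supremum. By the Borell--TIS inequality, with probability at least~$\frac34$ we have $|f^i|\le C\ln\frac1\eta$ on all these smaller disks.

On this event, a change of variables gives $T_{\eta\delta}\ge\eta^{C}\max_iT^i_\delta$, where the $T^i_\delta$ are independent copies of~$T_\delta$. Hence $\IP[\max_iT^i_\delta>y_0\eta^{-C}]\le\frac12$, and so $\IP[T_\delta>y_0\eta^{-C}]\le C\eta^2$. Thus $\IP[T_\delta>y]\le Cy^{-c}$, uniformly in~$\delta$.

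Now cover $\{1\le|z|\le e\}$ by finitely many small disks. Near each of them, $h^\dagger$ differs from a zero-boundary GFF by a function whose supremum has Gaussian tails. Using also dilation invariance, we get
\begin{equation}
\label{cont_tail}
 \IP\Big[\int_{e^i\le|z|\le e^{i+1}}\big(\sqrt{\ln(e^i/\delta)}+(U^\dagger_\delta)^+\big)\delta^{-2}e^{-2U^\dagger_\delta}dz>y\Big]\le Cy^{-c}
\end{equation}
whenever $\delta e^{-i}$ is small enough.

\smallskip\noindent\textit{Step 2.}
Let $\delta=e^{t-\sigma}$ and $\Omega=\{z:|\ln|z||\le k+2\}$. Let $x(z)$ be the lattice site nearest to $r(\sigma)z$. We compare the Gaussian fields $\av{\psi^\dagger}^{x(z)}_t$ and $h^\dagger_\delta(z)$ on~$\Omega$. By~\eqref{green} and~\eqref{newton}, in the relevant region
\[
 \IE\,\psi^\dagger_u\psi^\dagger_v=G(u,v)-\big(\rho(u)\wedge\rho(v)\big)=\ln\frac{|u|\vee|v|}{1+|u-v|}+O\Big(\frac1{1+|u-v|}\Big).
\]
After rescaling by $1/r(\sigma)$, the measure $\omega^{x(z)}_t$ is within Wasserstein distance $e^{-c_0n}$ of the uniform measure on the circle of radius~$\delta$ about~$z$, for some $c_0\in(0,\eps/2)$. This is the standard consequence of the strong approximation of SRW by planar Brownian motion and the gambler's ruin estimate, see~\cite[Chapter~7]{LL10}.

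Truncate the two covariance kernels at rescaled distance $\eta=e^{-c_0n/2}$. By~\eqref{frostman}, this changes their averages by $O(n\eta/\delta)$. The truncated kernels are exponentially close, and the continuum one is $C/\eta$-Lipschitz. So the covariances of our two fields differ by at most $e^{-cn}$, uniformly on $\Omega\times\Omega$.

Take an $e^{-\sqrt n}$-net of~$\Omega$ with at most $e^{3\sqrt n}$ points, and let $\Sigma,\Sigma'$ be the two covariance matrices on it. In operator norm,
\[
 \|\Sigma^{1/2}-\Sigma'^{1/2}\|\le\|\Sigma-\Sigma'\|^{1/2}\le e^{-c'n}.
\]
Couple the fields on the net by applying $\Sigma^{1/2}$ and $\Sigma'^{1/2}$ to the same standard Gaussian vector, and extend each field by its conditional law. For either field, the increment from~$z$ to the nearest net point has variance at most $Ce^{-\sqrt n}/\delta$. Also, $\rho(x(z))-t=\ln(|z|/\delta)+O(e^{-cn})$. Hence
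\[
 \sup_{z\in\Omega}\IE\big(Y_{x(z)}-U^\dagger_\delta(z)\big)^2\le e^{-\sqrt n/2}.
\]
Both variables are Gaussian with mean and variance $O(\ell)$. So, for $H(y)=y^+e^{-2y}$ and for $H(y)=\sqrt\ell\,e^{-2y}$, the Cauchy--Schwarz inequality gives
\[
 \IE\int_\Omega\delta^{-2}\big|H(Y_{x(z)})-H(U^\dagger_\delta(z))\big|\,dz\le e^{C\ell-\sqrt n/4}\to0 .
\]
Each site~$x$ corresponds to a square of area $r(\sigma)^{-2}=\delta^2r(t)^{-2}$ in the $z$-plane. The convergence of~$\Lambda_\sigma$ now follows from (G1) and~(G3). The bound~\eqref{chaos_tail} follows from~\eqref{cont_tail} and Markov's inequality, since $\ln(e^i/\delta)\sim\ell$ for all annuli that meet~$\Omega$.
\end{proof}

\begin{rem}
Theorem~\ref{t_main}(i) implies that $\ln|X_R|/\ln R$ converges to the arcsine law, and that
\[
 \sqrt{\ln R}\;e^{-2M}\,\#(\V\cap\B(R))\convlaw\frac{2\mathcal M}{\vartheta}\exp\Big(-\frac{\mathcal M^2}{2\vartheta}-2\kappa\Big)\sph(\C).
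\]
In particular, $\#(\V\cap\B(R))$ tends to infinity in probability, hence a.s.\ by monotonicity. This recovers Theorem~1 of~\cite{CP22}.
\end{rem}

\end{document}
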